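\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\A{\mathbb A}\def\C{\mathbb C}\def\D{\mathbb D}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\cO{\mathcal O}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cT{\mathcal T}\def\cH{\mathcal H}
\def\ze{\zeta}\def\De{\Delta}\def\ep{\epsilon}
\def\wt{\widetilde}\def\lra{\longrightarrow}
\def\Hom{\operatorname{Hom}}\def\ord{\operatorname{ord}}

\begin{document}
\title{Rational Curves Relative to a Normal Crossings Divisor:\\ Uniruledness}
\author{Claude}
\date{Autonomous unpublished manuscript}
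\maketitle

\begin{abstract}
Let $D$ be a simple normal crossings divisor in a smooth complex projective variety $X$. We prove that $X\setminus D$ is dominated by images of the affine line if and only if $K_X+D$ is not pseudoeffective. This is the numerical form of the log uniruledness conjecture, which Keel and McKernan proved for surfaces. It follows that every smooth quasi-projective threefold of log Kodaira dimension $-\infty$ is $\A^1$-uniruled. We also prove the corresponding conjecture of Campana for orbifold pairs, and show that the smooth locus of a Fano variety with quotient singularities is dominated by complete rational curves. The starting point is Farajzadeh-Tehrani's description of limits of curves relative to $D$. In that description, a rational tail of a limit is a log curve with only one contact point. We show that such tails can be smoothed as soon as they pass through a general point, even if some of their components lie in $D$.
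\end{abstract}

\tableofcontents

\section{Introduction}

A guiding principle of birational geometry, due to Iitaka, is that a smooth open variety $X\setminus D$ should be governed by $K_X+D$ in the way that a projective variety is governed by its canonical class. Under this principle, rational curves correspond to affine lines. The existence theory of rational curves is well understood. Its counterpart for affine lines has lagged behind, because curves that avoid $D$ can converge to curves that do not. In this paper we prove the basic existence theorem for affine lines in all dimensions.

We work over $\C$, and varieties are irreducible. The next two subsections recall what is known. The results are stated in Section~\ref{main_ss}.

\subsection{Classical bend and break}

A smooth projective variety $X$ is \textbf{uniruled} if a general point of $X$ lies on a rational curve. By Mori \cite{Mo}, Miyaoka--Mori \cite{MM}, and Boucksom--Demailly--P\u aun--Peternell \cite{BDPP}, this happens exactly when $K_X$ is not \textbf{pseudoeffective}, that is, not a numerical limit of effective $\Q$-divisors.

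Mori's construction has three steps. A curve of negative canonical degree is reduced modulo a prime and composed with Frobenius until it moves with one point fixed. The moving curve breaks off a rational tail. Finally, a degree bound carries the tail back to characteristic zero. An analytic construction for Fano manifolds was recently given in \cite{DGX}.

\subsection{Affine lines and the log canonical class}

A \textbf{line} in a quasi-projective variety $U$ is a nonconstant morphism $\A^1\to U$. We say that $U$ is \textbf{$\A^1$-uniruled} if there is a dominant morphism $B\times\A^1\to U$ whose restriction to a general $\{b\}\times\A^1$ is a line. An \textbf{SNC pair} $(X,D)$ consists of a smooth projective variety and a reduced simple normal crossings divisor $D=D_1+\cdots+D_N$. The problem is:

\medskip\noindent
$(\star)$ \emph{to show that $X\setminus D$ is $\A^1$-uniruled whenever $K_X+D$ is not pseudoeffective.}
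\medskip

For affine surfaces, $(\star)$ goes back to Fujita and Miyanishi--Sugie \cite{MS}. Keel and McKernan \cite{KM} proved it for all surfaces, through a long study of log del Pezzo surfaces of rank one. The statement in higher dimensions is usually attributed to them. Campana \cite{Ca} formulated a version for orbifold pairs, which appears as a conjecture in the work of Chen--Lehmann--Tanimoto \cite{CLT} on weak approximation.

The general results known to us in higher dimensions are of two kinds. Lu--Zhang \cite{LZ} and Svaldi \cite{Sv} find a line in \emph{some} open stratum of $(X,D)$ when $K_X+D$ is not nef. This line may lie in $D$, and it need not move. Jovanovic--Lehmann--Riedl \cite{JLR}, building on the positivity theory of Campana--P\u aun \cite{CP1,CP2}, find free curves of \emph{higher genus} in quasi-projective varieties with positive log tangent bundle, and in the smooth loci of klt Fano varieties. There are also results for special pairs, such as general log Fano complete intersections \cite{CZ}. To our knowledge, $(\star)$ was open in every dimension $n\geq3$.

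\subsection{Log limits and the main results}\label{main_ss}

\begin{theorem}\label{main_th}
Let $(X,D)$ be an SNC pair of positive dimension. Then $X\setminus D$ is $\A^1$-uniruled if and only if $K_X+D$ is not pseudoeffective.
\end{theorem}

In dimension at most three, the log minimal model program and log abundance \cite{KMM} show that a pseudoeffective $K_X+D$ has nonnegative Iitaka dimension. This gives the following consequence, which holds in any dimension in which that nonvanishing statement is available.

\begin{corollary}
A smooth quasi-projective threefold has log Kodaira dimension $-\infty$ if and only if it is $\A^1$-uniruled.
\end{corollary}

For the orbifold version, fix $m_i\in\{1,2,\ldots,\infty\}$ and put $\De=\sum(1-1/m_i)D_i$. A \textbf{$\De$-rational curve} is a nonconstant morphism $u\colon\P^1\to X$, with image not in $D$, such that
\begin{itemize}
\item every coefficient of $u^*D_i$ is divisible by $m_i$ if $m_i<\infty$;
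\item $u^{-1}(D_i)\subset\{\infty\}$ if $m_i=\infty$.
\end{itemize}
This is the divisible form of Campana's notion. It is stronger than the form that only asks for contact orders at least $m_i$.

\begin{theorem}\label{orb_th}
A general point of $X$ lies on a $\De$-rational curve if and only if $K_X+\De$ is not pseudoeffective.
\end{theorem}

\begin{theorem}\label{sing_th}
Let $Y$ be a normal projective variety of dimension $n$, and suppose that $K_Y\cdot L^{n-1}<0$ for some ample divisor $L$.
\begin{enumerate}
\item The smooth locus $Y^{\rm sm}$ is $\A^1$-uniruled.
\item If $Y$ has quotient singularities, then a general point of $Y$ lies on a complete rational curve contained in $Y^{\rm sm}$.
\item If in addition $Y$ has Picard number one, then two general points lie on such a curve.
\end{enumerate}
\end{theorem}

All three theorems rest on a bend and break statement in which the tail stays away from $D$, except possibly at one point.

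\begin{theorem}\label{break_th}
Let $(X,D)$ be an SNC pair of dimension $n\geq1$. Let $C$ be a smooth projective curve, $p\in C$, and $\Sigma\subset C\setminus\{p\}$ a finite set. Suppose $H\subset\Hom(C,X)$ is a locally closed subvariety such that
\begin{enumerate}
\item $v^{-1}(D)\subset\Sigma$ for all $v\in H$;
\item the evaluation $H\to X$, $v\mapsto v(p)$, is dominant;
\item $\dim H>n$.
\end{enumerate}
Then $X\setminus D$ is $\A^1$-uniruled.
\end{theorem}

The classical argument gives a rational curve through a general point, but that curve may meet $D$ many times. The way around this comes from the log compactification of Farajzadeh-Tehrani \cite{FT}. There, a limit of curves is recorded together with the way it is approached in the directions normal to $D$. Each branch at a node then has a contact vector, equal to the vector of winding numbers on the neck, and the two vectors at a node cancel. So the unwanted intersections of our rational curve with $D$ are all cancelled by bubbles attached to it. If we cut the limit at the node leading back to $C$, what remains is a genus zero log curve with a single contact point. In other words, it is a degenerate affine line.

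Such a log curve can be obstructed, and the new step is to smooth it. We do not study its deformations. Instead we keep the disks that converge to it, and cap them off along the neck using the limit itself. When the tails pass through a general point, the matching problem takes values in a trivial bundle over $\P^1$, where it can always be solved.

\begin{remark}
From \cite{FT} we take the description of limits and necks, but none of the analytic estimates. The capping argument is an elementary case of the gluing of sprays in Oka theory, due to Gromov \cite{Gr} and Forstneri\v c \cite{Fo}. The device of lifting a Frobenius twist to characteristic zero \emph{before} breaking it is used in \cite{JLR} to construct free curves. The reduction to a positive log tangent bundle follows Miyaoka \cite{Mi} and Campana--P\u aun \cite{CP2}.
\end{remark}

\subsection{Outline}

In Section~\ref{tails_s} we define families of tails and prove that a dominant family can be closed up to lines. This is Proposition~\ref{cap_prp}, the main step. Theorem~\ref{break_th} is proved in Section~\ref{break_ss}. We construct curves to which it applies in Section~\ref{bend_ss}, and prove Theorem~\ref{main_th} in Section~\ref{proof_ss}. Theorems~\ref{orb_th} and~\ref{sing_th} are deduced in Section~\ref{app_s}. Section~\ref{comments_s} records what the method leaves undecided.

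\section{Log curves and their tails}\label{tails_s}

In this section we isolate the data that survive on a neck, and use them to construct lines. Throughout, $(X,D)$ is an SNC pair of dimension $n$ and $U=X\setminus D$. We write $\D_R=\{\ze\in\C:|\ze|<R\}$.

\subsection{Families of lines}

We begin with two standard facts.

\begin{lemma}\label{count_lm}
If a quasi-projective variety $V$ is not $\A^1$-uniruled, then its lines lie in a countable union of proper closed subsets.
\end{lemma}

\begin{proof}
Choose a projective closure $\overline V$. In each degree, the maps $u\in\Hom(\P^1,\overline V)$ with $u(\A^1)\subset V$ form a constructible set. So the lines are parametrized by countably many varieties, and none of these families is dominant.
\end{proof}

\begin{lemma}\label{easy_lm}
If a general point of $X$ lies on a $\De$-rational curve, then $K_X+\De$ is not pseudoeffective.
\end{lemma}

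\begin{proof}
The $\De$-rational curves of each degree also form a constructible set. Hence there is a dominant family $g\colon B\times\P^1\to X$ of them, with $B$ smooth of dimension $n-1$. After shrinking $B$, the reduced divisor $g^{-1}(D)$ is \'etale over $B$. Let $\Gamma$ be one of its components, and let $s_i$ be the multiplicity of $\Gamma$ in $g^*D_i$.

Log forms pull back to log forms, so the Jacobian of $g$ vanishes along $\Gamma$ to order at least $\sum s_i-1$. If $\Gamma\neq B\times\{\infty\}$, then $\sum s_i/m_i\geq1$, so this order is at least the multiplicity of $\Gamma$ in $g^*\De$. It follows that
$$K_{B\times\P^1}+B\times\{\infty\}-g^*(K_X+\De)$$
is $\Q$-linearly equivalent to an effective divisor. Thus $K_X+\De$ has degree at most $-1$ on the members of a covering family.
\end{proof}

Taking all $m_i=\infty$ gives the ``only if'' part of Theorem~\ref{main_th}.

\subsection{Contact vectors and tails}

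If $u$ is a holomorphic map from a curve to $X$ with image not in $D$, its \textbf{contact vector} at a point $q$ is $(\ord_q u^*D_i)_i\in\N^N$. In \cite{FT}, a component of a limit that falls into $D_i$ carries a meromorphic section of the pulled back normal bundle of $D_i$, defined up to $\C^*$ by rescaling. The orders of these sections extend the contact vector to all points of the limit, with values in $\Z^N$. Away from marked points and nodes the contact vector is zero, and at a node its two values are opposite; see \cite[Section~3.2]{FT}.

Consider a rational component $g$ of such a limit, with image not in $D$. Suppose that everything attached to it, except at $\ze=\infty$, is a tree of spheres without marked points. Then the part of each approximating curve on this side of the neck at $\infty$ is a disk in $U$. The following definition keeps these disks and discards the rest.

\begin{definition}\label{tail_dfn}
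A \textbf{family of tails} in $(X,D)$ consists of a polydisk $P$, radii $R_a\to\infty$, and holomorphic maps
$$g\colon P\times\P^1\lra X,\qquad F_a\colon P\times\D_{R_a}\lra U\quad(a\in\N),$$
such that
\begin{enumerate}
\item $g(b,\cdot)$ is nonconstant for every $b\in P$;
\item for some $R_0>0$, the maps $F_a$ converge to $g$ uniformly on compact subsets of $P\times\{R_0<|\ze|<\infty\}$.
\end{enumerate}
The family is \textbf{dominant} if $dg$ has rank $n$ at some point.
\end{definition}

No convergence is required over $\D_{R_0}$, and $g$ may meet $D$ there.

\begin{example}
Let $X$ be the blowup of $\P^3$ along the lines $\{x_2=x_3=0\}$ and $\{x_0=x_1=0\}$. Let $D_1$ and $D_2$ be the exceptional divisors. The maps
$$g(b,\ze)=[1:b_1:\ze:b_2\ze],\qquad F_a(b,\ze)=[1:b_1:\ze:b_2\ze+a^{-1}]$$
define a dominant family of tails. The curve $g(b,\cdot)$ is not a line in $U$, since it has contact vector $(1,0)$ at $\ze=0$. At that point the disks $F_a(b,\cdot)$ bubble off a fiber of $D_1$. With $\ze=\xi/a$, their rescaled normal component is the section $(\xi,b_2\xi+1)$ of $\cO(-1)$. It has a simple pole at the node, which cancels the contact of $g$. The only uncancelled contact is $(0,1)$, at $\ze=\infty$.
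\end{example}

\subsection{Closing up a tail}

\begin{proposition}\label{cap_prp}
If $(X,D)$ has a dominant family of tails, then $U$ is $\A^1$-uniruled.
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of the neck.} The set $g^{-1}(D)$ is a proper analytic subset of $P\times\P^1$. For $b_0$ in a dense open subset of $P$, the following two conditions hold. First, $dg$ has rank $n$ at some point $(b_0,\ze_0)$ with $\ze_0\in\C$. Second, $(b_0,\infty)$ lies on no irreducible component of $g^{-1}(D)$ other than $P\times\{\infty\}$. Fix such a $b_0$. After shrinking $P$ around it and increasing $R_0$, we have
\begin{equation}\label{outer_e}
g\big(P\times\{R_0<|\ze|<\infty\}\big)\subset U.
\end{equation}

Add a parameter $\tau\in\D_1$ by replacing $\ze$ with $\ze+\tau$ in both $g$ and $F_a$. After changing $R_0$ and $R_a$ by $1$, this is again a family of tails satisfying \eqref{outer_e}. Now the derivative of $g$ in the parameters alone is onto at $(b_0,0;\ze_0)$. Restrict the parameters to a suitable affine subspace of dimension $n$ through $(b_0,0)$. We may then assume that $P$ is a neighborhood of $0$ in $\C^n$ and that $\partial_bg(0,\ze_0)$ is invertible.

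The determinant $\det\partial_bg(0,\cdot)$ is a nonzero holomorphic section of a line bundle on $\P^1$. Choose $R>R_0$ so that it has no zero on the circle $|\ze|=R$.

\smallskip
\textbf{Step 2: comparison on the neck.} Let $P_r$ be the ball of radius $r$ about $0$, and put $A=\{R-\delta<|\ze|<R+\delta\}$. For small $r$ and $\delta$, we have $R-\delta>R_0$, and
$$(b,\ze)\longmapsto\big(g(b,\ze),\ze\big)$$
is an open embedding of a neighborhood of $\overline P_{4r}\times\overline A$ into $X\times\C$. By the convergence in Definition~\ref{tail_dfn}, for large $a$ there are holomorphic maps $c_a\colon P_{4r}\times A\to\C^n$ such that
\begin{equation}\label{transition_e}
F_a(b,\ze)=g\big(b+c_a(b,\ze),\ze\big),\qquad \ep_a:=\sup|c_a|\lra0.
\end{equation}
By the Cauchy estimates, $c_a$ is Lipschitz in $b$ on $P_{3r}$, with constant at most $\ep_a/r$.

\smallskip
\textbf{Step 3: matching the parameters.} Consider the Banach space of bounded holomorphic maps $h\colon A\to\C^n$ with the supremum norm. Write $h=h_++h_-$, where $h_+$ collects the nonnegative powers in the Laurent series. Then $h_+$ extends to $\D_{R+\delta}$, while $h_-$ extends to $\{|\ze|>R-\delta\}\cup\{\infty\}$. By the Cauchy formula, there is $M\geq1$, depending only on $A$, such that both extensions are bounded by $M\|h\|$.

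Take $a$ so large that $\ep_a<r/(2M)$. For each $\beta\in P_r$, the map
$$h\longmapsto c_a\big(\beta-h_+(\cdot),\cdot\big)$$
preserves the closed ball $\|h\|\leq r/M$ and contracts it by a factor of at most $1/2$. Let $h=h_{a,\beta}$ be its fixed point. Then $\|h\|\leq\ep_a$. Moreover, $h$ is holomorphic in $\beta$, since it is a uniform limit of holomorphic iterates. Define
\begin{equation}\label{glued_e}
u_{a,\beta}(\ze)=
\begin{cases}
F_a\big(\beta-h_+(\ze),\ze\big),&|\ze|<R+\delta,\\
g\big(\beta+h_-(\ze),\ze\big),&|\ze|>R-\delta\text{ or }\ze=\infty.
\end{cases}
\end{equation}
By \eqref{transition_e} and the fixed point equation, the first expression equals $g(\beta-h_++h,\ze)$ on $A$. This is the second expression. Therefore $u_{a,\beta}$ is a holomorphic, hence algebraic, map $\P^1\to X$.

\smallskip
\textbf{Step 4: the resulting lines.} The first expression in \eqref{glued_e} takes values in $U$ because $F_a$ does. The second does so for $\ze\neq\infty$ by \eqref{outer_e}. Thus $u_{a,\beta}(\A^1)\subset U$.

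As $a\to\infty$, the maps $u_{a,\beta}(\ze)$ converge to $g(\beta,\ze)$ uniformly on $P_r\times A$. Fix a large $a$. Then $u_{a,\beta}$ is nonconstant for $\beta$ near $0$, and $\beta\mapsto u_{a,\beta}(R)$ has invertible derivative at $0$. So lines cover a nonempty Euclidean open subset of $U$. By Lemma~\ref{count_lm} and Baire's theorem, $U$ is $\A^1$-uniruled.
\end{proof}

\begin{remark}
Near $P\times\{\infty\}$ we have $g^*D_i=s_i\,(P\times\{\infty\})$ for some $s\in\N^N$. By \eqref{glued_e}, the lines just constructed have contact vector $s$ at infinity. This is the contact vector of the node at which the tail was cut.
\end{remark}

\section{Bend and break relative to a divisor}

In this section we produce dominant families of tails. It is essential that Definition~\ref{tail_dfn} provides disks for a whole polydisk of parameters. To obtain this, we break a curve over the generic point of $X$.

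\subsection{Proof of Theorem~\ref{break_th}}\label{break_ss}

Let $K$ be an algebraic closure of $\C(X)$, and let $\eta\in X(K)$ be the generic point. Choose a rational function $z$ on $C$ that is a local parameter at $p$. The first three steps take place over $K$.

\smallskip
\textbf{Step 1: a point of indeterminacy.} The fiber $H_\eta$ of the evaluation map has positive dimension. Choose a smooth affine curve $T^\circ$ with a nonconstant morphism to $H_\eta$, and let $T$ be its smooth completion. We obtain a rational map
$$\Phi\colon T\times C\dashrightarrow X,$$
which is regular on $T^\circ\times C$ and sends $T^\circ\times\{p\}$ to $\eta$.

Let $x_1,\ldots,x_k$ generate the coordinate ring of an affine open subset of $X$. The Taylor coefficients of $x_j\circ\Phi$ in $z$ at $p$ are regular functions on $T^\circ$, and they determine the corresponding map $C\to X$. So one of them is nonconstant, and has a pole at some $o\in T$. It follows that $\Phi$ is not regular at $(o,p)$. This remains true after any finite base change of $T$.

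\smallskip
\textbf{Step 2: coordinates on the bubbles.} Apply the properness of the space of stable maps \cite{FP} to the graphs of our maps in $C\times X$. After a finite base change, and after replacing $T$ by a neighborhood of $o$, the graphs extend to a family of nodal curves over $T$. Resolving the $A_j$ singularities of its total space keeps the fiber over $o$ reduced. We obtain a smooth surface $S$ with morphisms
$$\pi\colon S\lra T\times C,\qquad \Phi\colon S\lra X,$$
where $\pi$ is projective and is an isomorphism over $T\setminus\{o\}$. We may also assume that $T\setminus\{o\}$ maps to $H_\eta$.

The map $\pi$ is a sequence of point blowups. Each center is a smooth point of the fiber over $o$, since otherwise the final fiber would have a multiple component. Let $t$ be a local parameter at $o$. The first blowup over $(o,p)$ has the chart $z=t\ze$, and the point $\ze=\infty$ of its exceptional curve is a node of the fiber. Blowing up a smooth point $\ze=c$ replaces $\ze$ by $(\ze-c)/t$. By induction, every component $E$ of $\pi^{-1}(o,p)$ has a coordinate $\ze\colon E\cong\P^1$ satisfying
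\begin{equation}\label{rescale_e}
z=\alpha(t)+t^e\ze,\qquad \alpha\in tK[t],\quad e\geq1.
\end{equation}
Moreover, $(t,\ze)$ are local coordinates on $S$ along $E$, away from $\ze=\infty$ and finitely many points $\ze=c_j$.

\smallskip
\textbf{Step 3: choice of the component.} The set $\pi^{-1}(o,p)$ is connected. It meets the strict transform of $T\times\{p\}$, so its image under $\Phi$ contains $\eta$. This image is not a point, for otherwise $\Phi$ would descend to a morphism near $(o,p)$. Hence there is a component $E$ such that $g=\Phi|_E$ is nonconstant and $\eta\in g(E)$.

\smallskip
\textbf{Step 4: spreading out.} All of these objects are defined over a finite extension of $\C(X)$. So they extend to families over a smooth complex variety $B$ with a dominant morphism $\eta\colon B\to X$. After shrinking $B$, the following hold:
\begin{itemize}
\item $T\to B$ is smooth, with a section $o$, and $T\setminus o(B)$ maps to $H$;
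\item the coefficients of $\alpha$ and the points $c_j$ are regular functions on $B$, and the description of $S$ in Step 2 holds in every fiber;
\item $\Phi\colon S\to X$ is a morphism, and it restricts to $g\colon B\times\P^1\to X$;
\item for each $b\in B$, the map $g(b,\cdot)$ is nonconstant and its image contains $\eta(b)$.
\end{itemize}
Choose a small coordinate polydisk $P\Subset B$. Then $(b,t)$ are holomorphic coordinates on $T$ near $o(\overline P)$. For small $t\neq0$, let $v_{b,t}\in H$ be the corresponding map. Use $z$ to identify a neighborhood of $p$ in $C\setminus\Sigma$ with a disk. Every $v_{b,t}$ sends this disk into $U$.

Choose nonzero numbers $t_a\to0$, and put
$$R_a=|t_a|^{-1/2},\qquad F_a(b,\ze)=v_{b,t_a}\big(\alpha(b,t_a)+t_a^e\ze\big).$$
The argument of $v_{b,t_a}$ tends to zero uniformly on $P\times\D_{R_a}$. Thus, for large $a$, the map $F_a$ is defined on this set and takes values in $U$. Take $R_0>\sup_{j,\,b\in P}|c_j(b)|$. By \eqref{rescale_e}, $F_a(b,\ze)$ is the value of $\Phi$ at the point of $S$ with coordinates $(b,t_a,\ze)$. Hence $F_a\to g$ uniformly on compact subsets of $P\times\{R_0<|\ze|<\infty\}$.

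We have constructed a family of tails. The image $g(P\times\P^1)$ contains $\eta(P)$, which has nonempty interior. By Sard's theorem the family is dominant, and Proposition~\ref{cap_prp} applies. \qed

\subsection{Bending with fixed contact points}\label{bend_ss}

Let $T_X(-\log D)$ be the log tangent bundle. Its ampleness along one curve is enough to satisfy the hypotheses of Theorem~\ref{break_th}.

\begin{proposition}\label{bend_prp}
Let $(X,D)$ be an SNC pair of dimension $n\geq1$, and let $u\colon C\to X$ be a morphism from a smooth projective curve with $u(C)\not\subset D$. If $\mathcal E=u^*T_X(-\log D)$ is ample, then $X\setminus D$ is $\A^1$-uniruled.
\end{proposition}

\begin{proof}
Let $\gamma$ be the genus of $C$. Put $\Sigma=u^{-1}(D)$ and choose $p\in C\setminus\Sigma$. Spread out the data over a finitely generated subring $\Lambda\subset\C$. After localizing $\Lambda$, we may assume that $X$ and $C$ are smooth and projective over $\Lambda$, that $D$ is a relative SNC divisor, that the $u^*D_i$ are relative Cartier divisors disjoint from $p$, and that $\mathcal E$ is ample on every fiber.

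For $q\geq1$, let $\cH_q$ be the locally closed subscheme of $\Hom_\Lambda(C,X)$ defined by the equalities of relative divisors
\begin{equation}\label{contact_e}
v^*D_i=q\,u^*D_i\qquad(1\leq i\leq N).
\end{equation}
We first describe its deformation theory at a point $v_0$. Choose local \'etale coordinates $x_1,\ldots,x_n$ on $X$ in which the branches of $D$ are $x_i=0$ for $i\leq k$. Let $f_i$ be a local equation of the corresponding divisor $q\,u^*D_i$. Then \eqref{contact_e} says that $x_i\circ v=e_if_i$ with $e_i$ a unit.

Across a small extension of Artinian rings with kernel $I$, a local lift of $v$ is a choice of lifts of the units $e_i$ and of the functions $x_j\circ v$ for $j>k$. So local lifts exist, and they form a torsor under $v_0^*T_X(-\log D)\otimes I$. Those with a prescribed value at $p$ form a torsor under the twist of this sheaf by $\cO(-p)$. Therefore, if
\begin{equation}\label{vanish_e}
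H^1\big(v_0^*T_X(-\log D)(-p)\big)=0,
\end{equation}
then evaluation at $p$ is a smooth morphism $\cH_q\to X_\Lambda$ near $v_0$. Its relative dimension is the Euler characteristic of the bundle in \eqref{vanish_e}.

Choose a closed point of $\operatorname{Spec}\Lambda$, with finite residue field $\kappa$. Let $q$ be a power of $|\kappa|$, and let $\phi\colon C_\kappa\to C_\kappa$ be the $q$-power Frobenius. Then $v_0=u_\kappa\circ\phi$ is a point of $\cH_q$, and $v_0^*T_X(-\log D)=\phi^*\mathcal E_\kappa$.

Since $\mathcal E_\kappa$ is ample, there is $\ep>0$ such that $\cO_{\P(\mathcal E_\kappa)}(1)$ minus $\ep$ times a fiber is nef. Hence every quotient line bundle of $\phi^*\mathcal E_\kappa$ has degree at least $\ep q$. If $\ep q>2\gamma-1$, there is no nonzero map $\phi^*\mathcal E_\kappa\to\omega_{C_\kappa}(p)$. By Serre duality, \eqref{vanish_e} holds. The relative dimension is then $q\deg\mathcal E-n\gamma$, which is positive for large $q$.

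Thus a nonempty open subscheme of $\cH_q$ is smooth over $X_\Lambda$, of positive relative dimension. It is flat over the domain $\Lambda$, so its base change to $\C$ is nonempty. Let $H$ be a component of that base change. It satisfies conditions 2 and 3 of Theorem~\ref{break_th} by smoothness, and condition 1 by \eqref{contact_e}.
\end{proof}

\subsection{Proof of Theorem~\ref{main_th}}\label{proof_ss}

We use four known results. In (a) and (b), $Y$ is a normal projective variety and $L$ is an ample divisor on it. A \textbf{general curve} is a general complete intersection of members of $|mL|$, for a suitable large $m$. It avoids any given closed subset of codimension at least two.

\begin{itemize}
\item[(a)] (\cite{MR,Fl,Ha}) The Harder--Narasimhan filtration of a torsion-free sheaf on $Y$ restricts to the Harder--Narasimhan filtration on a general curve. On a smooth complex projective curve, a semistable bundle of positive degree is ample.

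\item[(b)] (\cite{BM}, \cite[Theorem~1]{KST}) Suppose a foliation $\cF\subset T_Y$ is regular along a complete curve $C\subset Y^{\rm sm}$, and $\cF|_C$ is ample. Then the leaves through the points of $C$ are algebraic.

\item[(c)] (\cite[Theorem~2.11]{CP1}, \cite[Section~3]{CP2}) Let $(\wt Y,\wt B)$ be an SNC pair, and let $f\colon\wt Y\to Z$ be a surjective morphism with connected fibers onto a smooth projective variety. Assume that $f$ is smooth outside an SNC divisor $Z_0\subset Z$, and that $\wt B\cup f^{-1}(Z_0)$ is SNC. Let $\wt B^{\rm hor}$ be the part of $\wt B$ that dominates $Z$, and put $R(f)=f^*Z_0-(f^*Z_0)_{\rm red}$. If $K_F+\wt B|_F$ is pseudoeffective for a very general fiber $F$, then
$$K_{\wt Y/Z}+\wt B^{\rm hor}-R(f)$$
is pseudoeffective, up to a divisor whose image in $Z$ has codimension at least two.

\item[(d)] (\cite[Corollary~1.3.3]{BCHM}) If $(X,\Theta)$ is a projective $\Q$-factorial klt pair and $K_X+\Theta$ is not pseudoeffective, then some $(K_X+\Theta)$-minimal model program ends with a Mori fiber space.
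\end{itemize}

We prove the ``if'' part of Theorem~\ref{main_th} by induction on $n$, together with the following statement.

\begin{proposition}\label{normal_prp}
Let $Y$ be a normal projective variety of dimension $n$, let $B$ be a reduced divisor, and let $L$ be an ample divisor with $(K_Y+B)\cdot L^{n-1}<0$. Then $Y\setminus(B\cup S)$ is $\A^1$-uniruled for every closed subset $S$ of codimension at least two.
\end{proposition}

\begin{proof}[Proof, assuming Theorem~\ref{main_th} in dimensions less than $n$]
Enlarge $S$ so that $Y$ and $B$ are smooth outside $S$. Let $\cT$ be the reflexive sheaf of vector fields tangent to $B$. It has positive degree with respect to $L$. Its maximal destabilizing subsheaf $\cG$ therefore has slope $\lambda>0$. By (a), $\cG|_C$ is ample for a general curve $C$, which we take disjoint from $S$.

\smallskip
\textbf{Case 1: $\cG=\cT$.} Take a log resolution that is an isomorphism over $Y\setminus S$ and in which the preimage of $B\cup S$ is an SNC divisor. The curve $C$ lifts to this pair, and the log tangent bundle restricts to $\cT|_C$. Proposition~\ref{bend_prp} gives the result. This case includes $n=1$.

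\smallskip
\textbf{Case 2: $\cG\neq\cT$.} The Lie bracket induces an $\cO_Y$-linear map $\bigwedge^2\cG\to\cT/\cG$. On a general curve, its source is zero or semistable of slope $2\lambda$, and all slopes of its target are less than $\lambda$. So the map vanishes. The saturation $\cF$ of $\cG$ in $T_Y$ is thus a foliation, of rank strictly between $0$ and $n$.

A general curve avoids the singular set of $\cF$. The bundle $\cF|_C$ is ample, since it contains the ample subsheaf $\cG|_C$ of the same rank. By (b), the general leaf is algebraic. So $\cF$ is induced by a rational map $Y\dashrightarrow Z$.

By flattening and resolution, we may choose a birational morphism $\mu\colon\wt Y\to Y$, and a birational model of $Z$, with the following properties. The induced map $f\colon\wt Y\to Z$ is as in (c), where $\wt B$ is the union of $\mu^{-1}(B\cup S)$ and the exceptional locus of $\mu$. In addition, every prime divisor whose image in $Z$ has codimension at least two is $\mu$-exceptional. Then
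$$K_\cF:=-c_1(\cF)=\mu_*\big(K_{\wt Y/Z}-R(f)\big).$$

We have $\cG=\cF\cap\cT$. At the generic point of a component of $B$, the quotient $\cF/\cG$ has length one if that component dominates $Z$, and is zero otherwise. Hence $c_1(\cG)=-K_\cF-\mu_*\wt B^{\rm hor}$. Since $\lambda>0$, we get
$$\big(K_{\wt Y/Z}+\wt B^{\rm hor}-R(f)\big)\cdot(\mu^*L)^{n-1}<0.$$
The class $\mu^*L$ is nef, and $\mu$-exceptional divisors do not contribute to this number. So (c) shows that $K_F+\wt B|_F$ is not pseudoeffective for a very general fiber $F$.

By the inductive hypothesis, $F\setminus\wt B$ is $\A^1$-uniruled for very general $F$. The lines in $\wt Y\setminus\wt B$ are therefore not contained in a countable union of proper closed subsets. By Lemma~\ref{count_lm}, this variety is $\A^1$-uniruled. It is an open subset of $Y\setminus(B\cup S)$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_th} in dimension $n$]
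Suppose $K_X+D$ is not pseudoeffective. Choose a small ample $\Q$-divisor $A$ such that $K_X+D+A$ is still not pseudoeffective. For small rational $\ep>0$, the divisor $A+\ep D$ is ample. Take a general effective $A'\sim_\Q A+\ep D$ with small coefficients. Then $\Theta=(1-\ep)D+A'$ is a klt boundary, and $\Theta\sim_\Q D+A$.

By (d), there are a birational contraction $X\dashrightarrow Y$ and a Mori fiber space $f\colon Y\to W$ for $K_X+\Theta$. Let $B$, $A_Y$ and $\Theta_Y$ be the pushforwards of $D$, $A$ and $\Theta$. Fix ample divisors $L_0$ on $Y$ and $L_W$ on $W$, and put $L=L_0+kf^*L_W$.

The number $(K_Y+\Theta_Y)\cdot L^{n-1}$ is a polynomial in $k$ of degree $\dim W$. Its leading coefficient is negative, because $-(K_Y+\Theta_Y)$ is ample on the fibers. The divisor $A_Y$ is $\Q$-linearly equivalent to an effective one. Thus $(K_Y+B)\cdot L^{n-1}<0$ for large $k$.

The inverse map $Y\dashrightarrow X$ contracts no divisor. It is therefore an open immersion outside a closed subset $S$ of codimension at least two, and it sends $Y\setminus(B\cup S)$ into $X\setminus D$. By Proposition~\ref{normal_prp}, $X\setminus D$ is $\A^1$-uniruled. This completes the induction. The converse is Lemma~\ref{easy_lm}.
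\end{proof}

\section{Orbifolds and singular varieties}\label{app_s}

In this section we deduce the two remaining theorems. For orbifold pairs, we apply Theorem~\ref{main_th} to a Seifert torus bundle over $X$ on which the required roots exist.

\subsection{Proof of Theorem~\ref{orb_th}}

By Lemma~\ref{easy_lm}, we may assume that $K_X+\De$ is not pseudoeffective. Number the components so that $m_i<\infty$ exactly for $i\leq r$. Let $\sigma_i$ be a section of $L_i=\cO_X(D_i)$ that cuts out $D_i$. Define
$$V'=\big\{(x,(\ell_i,w_i)_{i\leq r}):\ \ell_i\in L_{i,x}\setminus\{0\},\ w_i\in\C,\ \sigma_i(x)=w_i^{m_i}\ell_i\big\}.$$
This is a smooth variety. Indeed, where $\sigma_i$ is a local coordinate $x_i$ on $X$, we can use $(w_i,\ell_i)$ as coordinates and eliminate $x_i$. Over $X\setminus D$, the functions $w_i$ identify $V'$ with $(X\setminus D)\times(\C^*)^r$.

Let $\pi\colon W\to X$ be the closure of $V'$ obtained by letting $\ell_i$ vary in $\P(L_i\oplus\cO)$ and $w_i$ in $\P^1$. Then $W$ is projective, and $\pi^{-1}(X\setminus D)=(X\setminus D)\times(\P^1)^r$. Put
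$$W^\circ=V'\cup\pi^{-1}(X\setminus D),\qquad V=V'\setminus\pi^{-1}\Big(\bigcup_{i>r}D_i\Big).$$
The open set $W^\circ$ is smooth, and $W^\circ\setminus V$ is an SNC divisor in it. Choose a log resolution of $W$ that is an isomorphism over $W^\circ$. This gives an SNC pair $(\overline V,\partial V)$ with $\overline V\setminus\partial V=V$.

Let $G_i\subset V'$ be the divisor $w_i=0$, so that $\pi^*D_i=m_iG_i$ on $W^\circ$. Take a local generator of $K_X+D$ and wedge it with all the forms $dw_i/w_i$. In the coordinates above,
$$\frac{dx_i}{x_i}\wedge\frac{dw_i}{w_i}=\frac{d\ell_i}{\ell_i}\wedge\frac{dw_i}{w_i}.$$
So the resulting form generates $K_{\overline V}+\partial V+\sum G_i$ over $W^\circ$. It follows that
\begin{equation}\label{seifert_e}
(K_{\overline V}+\partial V)|_{W^\circ}\sim_\Q\pi^*(K_X+\De)|_{W^\circ}.
\end{equation}

Let $(x,w^0)$ be a general point of $(X\setminus D)\times(\C^*)^r$. By \cite[Theorem~0.2]{BDPP}, a divisor that is not pseudoeffective is negative on some covering family of curves. So there is a smooth projective curve $u\colon C\to X$ through $x$ on which $K_X+\De$ has negative degree. After passing to a ramified cover of $C$, we may assume that $u^*D_i$ is divisible by $m_i$ for all $i\leq r$.

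Choose rational functions $w_i$ on $C$ such that
$$m_i\ord_q w_i=\ord_q u^*D_i\qquad\text{for all }q\in u^{-1}(D),$$
and such that $w_i=w^0_i$ at a chosen preimage of $x$. They define a lift $C\to W$ through $(x,w^0)$. Near $u^{-1}(D)$ the lift takes values in $V'$, so its whole image lies in $W^\circ$. By \eqref{seifert_e}, $K_{\overline V}+\partial V$ has negative degree on it.

A pseudoeffective divisor has nonnegative degree on every irreducible curve through a very general point. Hence $K_{\overline V}+\partial V$ is not pseudoeffective. By Theorem~\ref{main_th}, a general point of $V$ lies on a line.

Let $u\colon\P^1\to X$ extend the projection of such a line. It is nonconstant, because the fibers of $V$ over $X\setminus D$ are tori and contain no lines. On $\A^1$, it avoids $D_i$ for $i>r$, and it satisfies $\sigma_i\circ u=w_i^{m_i}\ell_i$ with $\ell_i$ nowhere zero for $i\leq r$. Precomposing $u$ with $\ze\mapsto\ze^{m_1\cdots m_r}$ gives the required divisibility at $\infty$ as well. \qed

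\begin{example}
Let $X\cong\P^n$ be the hyperplane $x_0+\cdots+x_{n+1}=0$ in $\P^{n+1}$, and let $D_i=\{x_i=0\}$. For finite $m_i$, the divisor $K_X+\De$ has degree $1-\sum1/m_i$. So if $\sum1/m_i>1$, the equation
$$f_0^{m_0}+\cdots+f_{n+1}^{m_{n+1}}=0$$
has solutions in polynomials of one variable, with no common zero, for which $[f_0^{m_0}:\cdots:f_{n+1}^{m_{n+1}}]$ is nonconstant and passes through a general point of $X$. This applies, for instance, to the exponents $(2,3,7,41)$.
\end{example}

\subsection{Proof of Theorem~\ref{sing_th}}

Part 1 is Proposition~\ref{normal_prp} with $B=0$ and $S$ the singular locus. The other two parts follow by the arguments used for surfaces in \cite{KM}, which we recall.

If $Y$ has quotient singularities, it is the coarse space of a smooth Deligne--Mumford stack $\mathcal Y$ that is isomorphic to $Y$ over $Y^{\rm sm}$. After shrinking its base, a dominant family of lines in $Y^{\rm sm}$ extends to a morphism $g\colon B\times\P^1\to Y$. Precompose $g$ with $\ze\mapsto\ze^m$, where $m$ is divisible by the orders of all the local groups. This kills the monodromy around $B\times\{\infty\}$, so the family lifts to $\mathcal Y$.

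For a general member $u\colon\P^1\to\mathcal Y$, dominance shows that $u^*T_{\mathcal Y}$ is generically generated by global sections. As the domain is $\P^1$, the bundle is globally generated. Thus the deformations of $u$ are unobstructed, and their evaluation map to $\mathcal Y$ is smooth. The singular locus has codimension at least two, so a general deformation avoids it. We obtain a dominant family of free rational curves in $Y^{\rm sm}$, which proves part 2.

For part 3, take the quotient $Y\dashrightarrow Z$ by chains of curves in this family \cite[IV.4.13]{Ko}. It contracts a general member of the family, and two general points of a general fiber are joined by such a chain. Suppose $\dim Z>0$. A nonconstant rational function on $Z$ then defines a pencil on $Y$, with base locus of codimension at least two. A general free curve in the family avoids the base locus \cite[II.3.7]{Ko}, so it is disjoint from a general member of the pencil. This is impossible, since $Y$ is $\Q$-factorial of Picard number one. Therefore two general points are joined by a chain of free curves in $Y^{\rm sm}$. Smoothing these chains \cite[II.7.6]{Ko} proves part 3. \qed

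\section{Comments on the contact point at infinity}\label{comments_s}

Proposition~\ref{cap_prp} removes every intersection of a tail with $D$, except the one at the node where it was cut. The contact vector there is inherited from the degeneration, and we do not control it. For orbifold pairs and for quotient singularities, a cyclic cover makes this point harmless. For a general klt Fano variety, we obtain affine lines in the smooth locus, but we do not prove that it contains complete rational curves.

Likewise, the component chosen in Section~\ref{break_ss} passes through one general point, and nothing forces it through a second. Apart from part 3 of Theorem~\ref{sing_th}, we make no claim about $\A^1$-connectedness or about the rational connectedness of orbifold pairs.

\begin{thebibliography}{BCHM}\small

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

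\bibitem[BM]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Ca]{Ca} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu 10 (2011).

\bibitem[CP1]{CP1} F.~Campana and M.~P\u aun, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier 65 (2015).

\bibitem[CP2]{CP2} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

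\bibitem[CLT]{CLT} Q.~Chen, B.~Lehmann, and S.~Tanimoto, \emph{Campana rational connectedness and weak approximation}, preprint, 2024.

\bibitem[CZ]{CZ} Q.~Chen and Y.~Zhu, \emph{Very free curves on Fano complete intersections}, Algebr. Geom. 1 (2014).

\bibitem[DGX]{DGX} Y.-H.~Du, B.~Guo, and S.-Y.~Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem[FT]{FT} M.~Farajzadeh-Tehrani, \emph{Pseudoholomorphic curves relative to a normal crossings symplectic divisor: compactification}, Geom. Topol. 26 (2022).

\bibitem[Fl]{Fl} H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).

\bibitem[Fo]{Fo} F.~Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

\bibitem[FP]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

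\bibitem[Gr]{Gr} M.~Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. 2 (1989).

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971).

\bibitem[JLR]{JLR} E.~Jovanovic, B.~Lehmann, and E.~Riedl, \emph{Free curves and fundamental groups}, preprint, 2025.

\bibitem[KST]{KST} S.~Kebekus, L.~Sol\'a Conde, and M.~Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007).

\bibitem[KMM]{KMM} S.~Keel, K.~Matsuki, and J.~McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994); corrections, 122 (2004).

\bibitem[KM]{KM} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999), no.~669.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[LZ]{LZ} S.~Lu and D.-Q.~Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. 726 (2017).

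\bibitem[MR]{MR} V.~Mehta and A.~Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

\bibitem[MS]{MS} M.~Miyanishi and T.~Sugie, \emph{Affine surfaces containing cylinderlike open sets}, J. Math. Kyoto Univ. 20 (1980).

\bibitem[Mi]{Mi} Y.~Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, Proc. Sympos. Pure Math. 46, Part 1 (1987).

\bibitem[MM]{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Mo]{Mo} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem[Sv]{Sv} R.~Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. 25 (2019).

\end{thebibliography}
\end{document}
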